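\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{hyperref}
\setcitestyle{authoryear,round,citesep={;},aysep={,},yysep={;}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{^{\top}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\lr}[1]{\left(#1\right)}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\vh}{\hat{v}}

\title{A Tight Multi-Pass Lower Bound\\ for Trust Region Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

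\begin{document}
\maketitle

\begin{abstract}
The trust region problem can be solved to accuracy $\eps$ with $\tO(1/\sqrt{\eps})$ passes over the input and nearly linear memory.
We prove that this is optimal, with no assumption on what the algorithm computes.
Every randomized algorithm that scans an $n\times n$ matrix using at most $\eps n^{2-\gamma}$ bits of memory needs $\Omega(\gamma\log n/\sqrt{\eps})$ passes, even to find an approximate top eigenvector.
This matches the Lanczos method up to a constant factor.
The same argument shows that the square-root rates of accelerated gradient descent and of conjugate gradients are optimal, both in passes and in rounds of communication.
Bounds of this form were known for algorithms confined to matrix-vector products or to a linear span.
\end{abstract}

\section{Introduction}

Given a symmetric matrix $A\in\reals^{n\times n}$ and a vector $b\in\reals^n$, the \emph{trust region} problem is to
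\begin{align} \label{eq:problem}
\begin{array}{ll}
	\text{maximize} \quad & x\tr A x + 2b\tr x \\
	\text{subject to} \quad & \norm{x}^2 \le 1 ~.
\end{array}
\end{align}
It is the basic step of trust region methods \citep{conn}, and it contains two central tasks of numerical linear algebra.
For $b=0$ it asks for a top eigenvector, and for negative definite $A$ and small $b$ it asks for the solution of a linear system.

\citet{hazan} showed that an $\eps$-approximate solution can be found in time $\tO(N/\sqrt{\eps})$, where $N$ is the number of non-zero entries of the input.
Like the Lanczos method and accelerated gradient descent, their algorithm keeps a few vectors in memory and sweeps over the matrix about $1/\sqrt{\eps}$ times.
The number of sweeps is all that separates its running time from the size of the input.
Are that many sweeps necessary?

The existing evidence comes from oracle models.
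If the algorithm can only multiply $A$ by vectors, then square-root rates are optimal for convex quadratics \citep{nemirovski}, for the trust region problem \citep{carmon}, and for eigenvectors, where randomized algorithms need $\Omega(\log n/\sqrt{\eps})$ products \citep{simchowitz,bakshi}.
For linear systems, see also \citet{braverman} and \citet{derezinski}.
However, an algorithm that reads the entries of $A$ has many other options.
It can relax coordinates as it goes, sample or quantize entries, factor submatrices, or build a preconditioner much larger than a vector.
Oracle bounds say nothing about such methods.

Much less is known once the oracle is removed.
\citet{dagan} proved that one pass requires quadratic memory for regression and for finding a null vector.
\citet{kacham} allowed $n^{2-\gamma}$ general linear measurements of the matrix per round and obtained a bound of $\Omega(\log n/\log\log n)$ rounds, which does not grow with the accuracy.
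In distributed optimization, \citet{arjevani} showed that accelerated methods are round-optimal under a linear-span assumption; for unrestricted protocols their bound covers a single round.
Quadratic communication bounds for exact linear algebra (e.g., \citealt{vempala}) do not address the dependence on conditioning.
We know of no earlier bound of order $1/\sqrt{\eps}$ for unrestricted algorithms that have enough memory to hold a vector.

There are two obstacles.
First, the memory exceeds the dimension, so the sparse instances behind the classical oracle bounds can simply be stored.
Bounds of more than logarithmically many passes are rare in this regime, even for graph problems \citep{guruswami,assadi}.
Second, the Lanczos method improves its correlation with the answer by a factor of only $1+O(\sqrt{\eps})$ per pass.
A proof that gives away a constant factor per pass therefore cannot go beyond $O(\log n)$ passes.

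\paragraph{Our contribution.}
We show that reading the entries does not help unless the algorithm can store nearly all of them.
For every constant $\gamma>0$ and every memory size between $\tO(n)$ and $\eps n^{2-\gamma}$ bits, the number of passes needed for an $\eps$-approximate top eigenvector is $\Theta(\log n/\sqrt{\eps})$.
Thus the running time of Hazan and Koren is optimal, up to logarithmic factors, among all algorithms that scan their input and have memory in this range.
We also obtain tight bounds of $\Omega(1/\sqrt{\eps})$ passes for concave instances, and of $\Omega(\sqrt{\kappa})$ passes for solving positive definite systems of condition number $\kappa$ to constant accuracy.
The results are unconditional, and they follow from tradeoffs between rounds and bits in two-party communication.

The hard instance gives each of two players a random subspace of slightly less than half the dimension, with one common direction planted in both.
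We track how much the transcript tells each player about this direction.
Showing that information about a planted vector grows at most geometrically is the strategy of \citet{simchowitz}, who carried it out for matrix-vector queries.
Random subspaces were used for communication bounds by \citet{klartag} and \citet{dagan}.

The new step is to bound the growth caused by an \emph{arbitrary} message, with no loss in the constant.
We derive this from a classical inequality on sections of star bodies, due to \citet{busemann} and \citet{grinberg}.
Its entropic form implies that a message multiplies the information by at most the ratio between the codimension and the dimension of the subspaces, up to a small additive term.
For our instance that ratio is $1+O(\sqrt{\eps})$.

\section{Setup and Statement of Results}

We consider instances of \eqref{eq:problem} with $\norm{A}_2\le1$ and $\norm{b}\le1$, where $\norm{\cdot}_2$ is the spectral norm.
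An \emph{$\eps$-approximate solution} is a feasible vector whose value is within $\eps$ of the optimum.
The dimension $n=2m$ is even, logarithms are natural, and $\tO$ hides polylogarithmic factors.
An algorithm or protocol \emph{solves} a task if it succeeds with probability at least $2/3$ on every admissible input.

\begin{definition} \label{def:models}
A $(p,S)$-algorithm reads the entries of $A$ row by row, makes $p$ such passes, and retains at most $S\ge1$ bits from one entry to the next.
It has free access to $b$ and to its random bits, and computes its output from these and its final memory.

In a $(t,C)$-protocol, Alice holds the first $m$ rows of $A$ and Bob holds the last $m$.
Both know $b$, and they share random bits.
On every input they exchange at most $t$ alternating prefix-free messages, of total length at most $C\ge1$ bits.
A designated player then computes the output from the transcript and from his or her own input.
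\end{definition}

Neither model restricts computation.
In the statements below, $c$ and $\eps_0$ are positive absolute constants, and $n^{-2}\le\eps\le\eps_0$.
All of the bounds hold even if each entry of the input has $O(\log n)$ bits.
Our main result concerns the purely quadratic case.

\begin{theorem} \label{thm:main}
Every $(t,C)$-protocol that finds an $\eps$-approximate solution of \eqref{eq:problem} on instances with $b=0$ satisfies
\[
	t \;\ge\; \frac{c}{\sqrt{\eps}}\,\log\lr{1+\frac{\sqrt{\eps}\,n^2}{C}} .
\]
\end{theorem}

The second result concerns the concave case.

\begin{theorem} \label{thm:concave}
Suppose that a $(t,C)$-protocol solves one of the following tasks:
\begin{enumerate}
\item[(a)] find an $\eps$-approximate solution of \eqref{eq:problem} when $A$ is negative definite;
\item[(b)] given $b$ and the rows of a matrix $B$ with $\eps I\preceq B\preceq I$, find $x$ such that $\norm{x-B^{-1}b}\le\frac14\norm{B^{-1}b}$.
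\end{enumerate}
Then $t\ge c\cdot\min\set{1/\sqrt{\eps},\; n^2/C}$.
\end{theorem}

In task (b) the condition number is at most $\kappa=1/\eps$, so the first term in the minimum is $\sqrt{\kappa}$.
Both theorems translate into bounds on the number of passes.

\begin{corollary} \label{cor:passes}
Every $(p,S)$-algorithm for the task of Theorem~\ref{thm:main} satisfies
\[
	p \;\ge\; \frac{c}{\sqrt{\eps}}\,\log\lr{1+n\sqrt{\eps/S}} .
\]
In particular, $S\le\eps n^{2-\gamma}$ implies $p=\Omega(\gamma\log n/\sqrt{\eps})$.
Every $(p,S)$-algorithm for either task of Theorem~\ref{thm:concave} satisfies $p\ge c\cdot\min\{1/\sqrt{\eps},\;n/\sqrt{S}\}$.
\end{corollary}

The proofs appear in Section~\ref{sub:analysis}.
Padding an instance of dimension about $\sqrt{N}$ with zeros gives a version for sparse inputs: with $N$ non-zero entries and memory $\eps N^{1-\gamma}$, one needs $\Omega(\gamma\log N/\sqrt{\eps})$ passes.

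\paragraph{Tightness.}
A product with $A$ costs one pass.
For $b=0$, the Lanczos method uses $O(\log n/\sqrt{\eps})$ products \citep{kuczynski}, and this remains true in $O(\log(n/\eps))$-bit arithmetic \citep{musco}.
If its recurrence is run twice, it stores only a constant number of vectors and a small tridiagonal matrix.
So for constant $\gamma$ the first bound of Corollary~\ref{cor:passes} is tight up to a constant factor whenever $\tO(n)\le S\le\eps n^{2-\gamma}$.
For general $b$ it is matched up to logarithmic factors by \citet{hazan}.
Accelerated gradient descent solves tasks (a) and (b) with $O(1/\sqrt{\eps})$ products.

\paragraph{Scope.}
The bounds concern finding a solution vector, and we do not prove them for estimating the optimal value alone.
They do not apply to algorithms with random access to the entries.
For $\eps<S/n^2$ they level off at $n/\sqrt{S}$ passes, and we do not know the right answer in that range.

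\section{The Reduction} \label{sec:reduction}

Both theorems are proved by reduction from the same two-player game.
This section describes the game and the matrix that encodes it.

\paragraph{Planted intersection.}
Fix an integer $k$ with $m/4\le k<m/2$ and a real number $s\ge0$, and put
\[
	\theta=\frac{m-2k}{m} ~.
\]
Thus $0<\theta\le1/2$ and $\theta m\ge1$.
Draw a uniformly random unit vector $v\in\reals^m$, and let $\vh=(v,v)/\sqrt2\in\reals^n$.
Given $v$, draw independently:
\begin{itemize}
\item two uniformly random $k$-dimensional subspaces $U,V\subset\reals^m$ that contain $v$;
\item a \emph{hint} $Y=\sqrt{s}\,\vh+g$, where $g$ is a standard Gaussian vector in $\reals^n$.
\end{itemize}
Alice receives $U$, Bob receives $V$, and both receive $Y$.
They communicate as in Definition~\ref{def:models}, and they \emph{win} if their output $x\in\reals^n$ has $\norm{x}\le1$ and $|x\tr\vh|\ge1/4$.
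The hint will supply the linear term in the concave case, and for $s=0$ it carries no information.
The following theorem, proved in Section~\ref{sec:information}, is the core of the paper.

\begin{theorem} \label{thm:game}
Let $m\ge1000$.
If a $(t,C)$-protocol wins the planted intersection game with probability at least $1/2$, then
\[
	\frac{m}{400} \;\le\; \frac{s}{2}+\lr{C+\frac{ms}{2}}\frac{e^{4\theta t}-1}{\theta m} ~.
\]
\end{theorem}

\paragraph{The matrix.}
Let $P_U$ and $P_V$ be the orthogonal projections onto the two subspaces, and define
\begin{align} \label{eq:K}
	K=\lr{\begin{array}{cc} 2I-P_U & -I \\ -I & 2I-P_V \end{array}} .
\end{align}
Alice knows the first $m$ rows of $K$ and Bob knows the last $m$.
For $x=(x_1,x_2)$,
\begin{align} \label{eq:form}
	x\tr Kx=\norm{(I-P_U)x_1}^2+\norm{(I-P_V)x_2}^2+\norm{x_1-x_2}^2 .
\end{align}
Hence $0\preceq K\preceq 3I$ and $K\vh=0$.
We need to know that the rest of the spectrum stays away from zero.
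Write $K^+$ for the pseudoinverse, and let $c_0=2\cdot10^6$.

\begin{lemma} \label{lem:spectrum}
Let $m\ge1000$.
With probability at least $0.95$, the kernel of $K$ is spanned by $\vh$, all other eigenvalues of $K$ are at least $\theta^2/c_0$, and $\trace(K^+)\le c_0m/\theta$.
\end{lemma}

The spectral gap is of order $\theta^2$, while the game takes about $1/\theta$ messages for each doubling of the information.
This is the source of the square root.

\subsection{Analysis} \label{sub:analysis}

We begin with the spectrum of $K$, and then deduce the results of Section~2 from Theorem~\ref{thm:game}.

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
We use two standard facts on matrices with independent standard Gaussian entries.
If $G$ is $r\times(r+q)$ with $r,q\ge2$, then
\[
	\E\norm{G^+}_F^2=\frac{r}{q-1} \qquad\text{and}\qquad \E\norm{G^+}_2\le\frac{e\sqrt{r+q}}{q}
\]
\citep[Proposition~10.2]{halko}.
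If $G$ is $r\times r'$, then $\norm{G}_2\le\sqrt{r}+\sqrt{r'}+\tau$ except with probability $e^{-\tau^2/2}$ \citep{davidson}.

Condition on $v$ and identify $v^\perp$ with $\reals^{m-1}$.
The complements $U^\perp$ and $V^\perp$ are independent uniform subspaces of $v^\perp$ of dimension $m-k$.
We may therefore generate them as the ranges of independent Gaussian matrices $G_1,G_2$ of size $(m-1)\times(m-k)$.
The matrix $G=(G_1~G_2)$ has size $(m-1)\times(m+\theta m)$, so
\[
	\E\norm{G^+}_F^2\le\frac1\theta \qquad\text{and}\qquad \E\norm{G^+}_2\le\frac{4}{\theta\sqrt m} ~.
\]
By Markov's inequality and a union bound, with probability at least $0.96-2e^{-m/2}\ge0.95$ the matrix $G$ has full row rank and
\[
	\norm{G^+}_F^2\le\frac{50}{\theta} ~, \qquad
	\norm{G^+}_2\le\frac{200}{\theta\sqrt m} ~, \qquad
	\norm{G_1}_2,\norm{G_2}_2\le3\sqrt m ~.
\]
On this event $I-P_U\succeq G_1G_1\tr/(9m)$, and likewise for $V$.
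So the matrix $L=2I-P_U-P_V$, which annihilates $v$, satisfies $L\succeq GG\tr/(9m)$ on $v^\perp$.
Its eigenvalues on $v^\perp$ are thus at least $\theta^2/360000$, and $\trace(L^+)\le450m/\theta$.

Now make the orthogonal change of variables $x_1=(y+w)/\sqrt2$, $x_2=(y-w)/\sqrt2$.
Applying the inequality $\norm{a+a'}^2\ge\frac12\norm{a}^2-\norm{a'}^2$ to the first two terms of \eqref{eq:form} gives
\[
	x\tr Kx \;\ge\; \tfrac14\,y\tr Ly-\norm{w}^2+2\norm{w}^2 \;=\; \tfrac14\,y\tr Ly+\norm{w}^2 .
\]
The right-hand side vanishes only on multiples of $\vh$.
By monotonicity of eigenvalues, the other eigenvalues of $K$ are at least $\theta^2/1440000$, and $\trace(K^+)\le1800m/\theta+m$.
\end{proof}

For both theorems we choose $k=\lfloor(1-7000\sqrt{\eps})\,m/2\rfloor$.
Since $2/m=4/n\le4\sqrt{\eps}$, this gives
\begin{align} \label{eq:theta}
	7000\sqrt{\eps}\;\le\;\theta\;\le\;7004\sqrt{\eps} ~.
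\end{align}
If $\eps_0$ is small enough, then $m/4\le k<m/2$, and also $m\ge1000$ because $n^{-2}\le\eps_0$.

Before running the given protocol, the players round every entry of the input to a multiple of $2^{-\lceil6\log_2n\rceil}$, using a common rule.
This needs no communication and preserves symmetry.
It changes the matrix and the vector by at most $n^{-5}$ in norm.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s=0$ and $A=(3I-K)/4$.
The eigenvalues of $A$ lie in $[0,3/4]$, and $A\vh=\frac34\vh$.
The players run the protocol on the rounded matrix, which has norm at most one.
With probability at least $0.95\cdot\frac23>\frac12$, the conclusion of Lemma~\ref{lem:spectrum} holds and the protocol succeeds.
Assume that this is the case.

Rounding changes the objective by at most $n^{-5}\le\eps$ on the unit ball, so the output $x$ has $x\tr Ax\ge\frac34-3\eps$.
Put $a=x\tr\vh$.
Since $\norm{x}\le1$,
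\[
	x\tr Ax \;\le\; \frac34\norm{x}^2-\frac{\theta^2}{4c_0}\lr{\norm{x}^2-a^2}
	\;\le\; \frac34-\frac{\theta^2}{4c_0}\lr{1-a^2} .
\]
By \eqref{eq:theta} we get $1-a^2\le12c_0\eps/\theta^2\le\frac12$, and the players win the game.
Theorem~\ref{thm:game} now yields
\[
	t \;\ge\; \frac{1}{4\theta}\log\lr{1+\frac{\theta m^2}{400\,C}}
	\;\ge\; \frac{1}{28016\sqrt{\eps}}\log\lr{1+\frac{\sqrt{\eps}\,n^2}{C}} . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concave}]
Let $c_1=1000c_0$, and take
\[
	s=2c_1\theta m ~, \qquad B=\frac{K+\theta^2I}{4} ~, \qquad b=\frac{\theta^2}{8\sqrt s}\,Y ~.
\]
Then $\frac{\theta^2}{4}I\preceq B\preceq\frac{13}{16}I$, and both players know $b$.

\paragraph{The exact solution.}
Since $K\vh=0$, we have
\[
	B^{-1}b=\frac{\vh}{2}+\frac{\xi}{2\sqrt s} ~, \qquad\text{where}\quad \xi=\theta^2(K+\theta^2I)^{-1}g ~.
\]
Suppose that $K$ satisfies the conclusion of Lemma~\ref{lem:spectrum}.
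The noise $g$ is independent of $(v,U,V)$.
Summing over the eigenvalues $\lambda_i$ of $K$, and using $(\lambda_i+\theta^2)^2\ge4\lambda_i\theta^2$ for the non-zero ones, gives
\[
	\E_g\norm{\xi}^2=\sum_{i=1}^n\frac{\theta^4}{(\lambda_i+\theta^2)^2}
	\le 1+\frac{\theta^2}{4}\trace(K^+)
	\le c_0\theta m ~.
\]
By Markov's inequality, $\norm{\xi}^2\le20c_0\theta m=s/100$ with conditional probability at least $0.95$.
Therefore $\norm{B^{-1}b-\vh/2}\le0.05$ with probability at least $0.9$.
Assume that this event occurs.
It implies in particular that $\norm{b}\le1/2$.

\paragraph{Winning the game.}
Let $\tilde B$ and $\tilde b$ be the rounded inputs, and let $\tilde x=\tilde B^{-1}\tilde b$.
By \eqref{eq:theta}, we have $\eps I\preceq\frac{\theta^2}{8}I\preceq\tilde B\preceq I$ and $\|\tilde b\|\le1$, so the rounded instance is admissible.
Moreover $\norm{\tilde x-B^{-1}b}\le2n^{-5}/\eps\le0.01$, whence $\norm{\tilde x-\vh/2}\le0.06$.

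A solution $x$ of task (b) has $\norm{x-\tilde x}\le0.56/4=0.14$.
For task (a), take $A=-\tilde B$.
The point $\tilde x$ is feasible, and the objective equals a constant minus $(x-\tilde x)\tr\tilde B(x-\tilde x)$.
So an $\eps$-approximate solution has $\norm{x-\tilde x}^2\le8\eps/\theta^2\le0.14^2$.
In both cases $\norm{x-\vh/2}\le0.2$, which gives $\norm{x}\le1$ and $x\tr\vh\ge0.3$.
Thus the players win with probability at least $0.9\cdot\frac23>\frac12$.

\paragraph{Number of messages.}
If $t>1/(4\theta)$, we are done by \eqref{eq:theta}.
Otherwise $e^{4\theta t}-1\le8\theta t$, and Theorem~\ref{thm:game}, divided by $m$, gives
\[
	\frac{1}{400} \;\le\; c_1\theta+8t\lr{\frac{C}{m^2}+c_1\theta} .
\]
For small enough $\eps_0$ we have $c_1\theta\le1/800$.
Hence $t\ge\frac{1}{6400}(C/m^2+c_1\theta)^{-1}$, and the claim follows from \eqref{eq:theta}.
\end{proof}

By \eqref{eq:form}, the form $x\tr Bx$ is a sum of two strongly convex quadratics, one known to each player.
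So Theorem~\ref{thm:concave} also applies in the usual model of distributed optimization, where each machine holds one summand of the objective.

\begin{proof}[Proof of Corollary~\ref{cor:passes}]
The players simulate a $(p,S)$-algorithm by handing over its memory after row $m$ and after row $n$ of each pass.
This is a $(2p,2pS)$-protocol.
Put $R=n\sqrt{\eps/S}$.
If $2p\sqrt{\eps}\ge R$, then $2p\ge\log(1+R)/\sqrt{\eps}$.
Otherwise
\[
	\frac{\sqrt{\eps}\,n^2}{2pS}=\frac{R^2}{2p\sqrt{\eps}}>R ~,
\]
and Theorem~\ref{thm:main} gives $2p\ge c\log(1+R)/\sqrt{\eps}$.
For the other two tasks, Theorem~\ref{thm:concave} shows that $2p\ge c/\sqrt{\eps}$ or $4p^2S\ge cn^2$.
Both claims follow after decreasing $c$.
\end{proof}

\section{Bounding the Information in Each Round} \label{sec:information}

It remains to prove Theorem~\ref{thm:game}.
We write $\Ent$, $\MI$ and $\KL$ for entropy, mutual information and relative entropy.
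Let $\sigma$ be the uniform distribution on the unit sphere of $\reals^m$, let $\sigma_U$ be the uniform distribution on the unit sphere of a subspace $U$, and let $\nu$ be the uniform distribution on $k$-dimensional subspaces.
By rotational symmetry, the pair $(U,v)$ in the game can also be generated by drawing $U\sim\nu$ and then $v\sim\sigma_U$.
The same holds for $(V,v)$.

By averaging, we may fix the random bits of the protocol so that it still wins with probability at least $1/2$.
Let $\Pi_j$ denote the first $j$ messages, padded with empty messages if the protocol stops early.
The quantities we track are
\[
	\alpha_j=\MI(v;\Pi_j\mid U,Y) \qquad\text{and}\qquad \beta_j=\MI(v;\Pi_j\mid V,Y) ~,
\]
which measure what Alice and Bob, respectively, have learned about $v$ from the conversation.
They are finite, because for each value of $Y$ there are at most $2^C$ transcripts.

The proof compares $\alpha_j$ and $\beta_j$, in two opposite directions, with what an outside observer learns.
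The first comparison is a variant of the fact that internal information is at most external information \citep{barak}.

\begin{lemma} \label{lem:internal}
For every $j$ we have $\alpha_j+\beta_j\le\MI(v;\Pi_j\mid Y)$.
If Alice sends the $j$-th message then $\alpha_j=\alpha_{j-1}$, and if Bob sends it then $\beta_j=\beta_{j-1}$.
\end{lemma}

\begin{proof}
Suppose that Alice sends the $j$-th message $M$; the other case is symmetric.
Write $Z=(Y,\Pi_{j-1})$.
The message is a function of $(U,Z)$, so $\alpha_j-\alpha_{j-1}=\MI(v;M\mid U,Z)=0$.

The subspaces $U$ and $V$ are independent given $(v,Y)$.
For fixed $Y$, the pairs $(U,V)$ that produce a given value of $\Pi_{j-1}$ form a product set, so $U$ and $V$ are also independent given $(v,Z)$.
Hence $M$ is independent of $V$ given $(v,Z)$, and
\begin{align*}
	\beta_j-\beta_{j-1}
	&=\Ent(M\mid V,Z)-\Ent(M\mid v,V,Z) \\
	&\le\Ent(M\mid Z)-\Ent(M\mid v,Z) \\
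	&=\MI(v;\Pi_j\mid Y)-\MI(v;\Pi_{j-1}\mid Y) ~.
\end{align*}
Summing over the messages proves the inequality.
\end{proof}

The second comparison is geometric.
It says that a random vector can be far from uniform only if it is far from uniform inside $U$, or if $U$ itself is very far from uniform.
We prove it in Section~\ref{sub:sections}.

\begin{lemma} \label{lem:entropy}
Let $Q$ be any joint distribution of a $k$-dimensional subspace $U\subset\reals^m$ and a unit vector $v\in U$.
Denote its marginals by $Q_U$ and $Q_v$, and the conditional distribution of $v$ by $Q_{v|U}$.
Then
\[
	k\cdot\KL(Q_v\,\|\,\sigma) \;\le\; m\cdot\E_{U\sim Q_U}\,\KL(Q_{v|U}\,\|\,\sigma_U)+\KL(Q_U\,\|\,\nu) ~.
\]
\end{lemma}

The exact coefficients are essential.
The ratio $m/k$ is only slightly larger than $2$, and Lemma~\ref{lem:internal} will let us subtract $1$ from it.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
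Let $h=\MI(v;Y)$.
Then $h\le\E\,\KL\big(N(\sqrt s\,\vh,I)\,\|\,N(0,I)\big)=s/2$.
Since $Y$ is independent of $U$ given $v$,
\begin{align} \label{eq:hint}
	\MI(U;Y)+\MI(v;Y\mid U)=\MI(U,v;Y)=h ~,
\end{align}
and the same identity holds with $V$ in place of $U$.

\paragraph{Growth of information.}
Apply Lemma~\ref{lem:entropy} to the conditional distribution of $(U,v)$ given $(Y,\Pi_j)$, and take the expectation over $(Y,\Pi_j)$.
The reference measures $\sigma$, $\sigma_U$ and $\nu$ are the corresponding prior distributions, so we obtain
\[
	k\cdot\MI(v;Y,\Pi_j) \;\le\; m\cdot\MI(v;Y,\Pi_j\mid U)+\MI(U;Y,\Pi_j) ~.
\]
By the chain rule, the left-hand side is at least $k\cdot\MI(v;\Pi_j\mid Y)$.
The right-hand side equals
\[
	m\cdot\MI(v;Y\mid U)+m\alpha_j+\MI(U;Y)+\MI(U;\Pi_j\mid Y) ~,
\]
which is at most $mh+m\alpha_j+C$, by \eqref{eq:hint} and because $\Ent(\Pi_j\mid Y)\le C$.
Combining this with Lemma~\ref{lem:internal} gives $k(\alpha_j+\beta_j)\le m\alpha_j+C+mh$, that is,
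\[
	\beta_j \;\le\; \rho\,\alpha_j+\frac{C+mh}{k} ~, \qquad\text{where}\quad \rho=\frac{m-k}{k}>1 ~.
\]
By symmetry, the same inequality holds with $\alpha_j$ and $\beta_j$ exchanged.

Put $\Phi_j=\max\set{\alpha_j,\beta_j}$, so that $\Phi_0=0$.
By Lemma~\ref{lem:internal}, each message leaves the sender's quantity unchanged, and the last inequality bounds the receiver's quantity in terms of the sender's.
Therefore $\Phi_j\le\rho\,\Phi_{j-1}+(C+mh)/k$.
Since $k(\rho-1)=\theta m$ and $\rho\le1+4\theta\le e^{4\theta}$, we conclude that
\begin{align} \label{eq:growth}
	\Phi_t \;\le\; \frac{C+mh}{k}\cdot\frac{\rho^t-1}{\rho-1}
	\;\le\; (C+mh)\,\frac{e^{4\theta t}-1}{\theta m} ~.
\end{align}

\paragraph{Information needed to win.}
Say that Bob produces the output $x=(x_1,x_2)$, which is then a function of $(V,Y,\Pi_t)$.
Let $q\ge1/2$ be the probability of winning.
Let $q_0$ be the probability of winning in a modified experiment, in which $(V,Y,\Pi_t)$ keeps its distribution but $v$ is drawn afresh from $\sigma_V$.

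If $\norm{x}\le1$, then $x\tr\vh=z\tr v$ for the vector $z=P_V(x_1+x_2)/\sqrt2$, which has norm at most one.
A fixed coordinate of a uniform unit vector in $\reals^k$ is at least $a$ with probability at most $e^{-ka^2/2}$ \citep[Lemma~2.2]{ball}.
Taking $a=1/4$ shows that $q_0\le2e^{-k/32}$.

The relative entropy between the two experiments is $\MI(v;Y,\Pi_t\mid V)$.
The data processing inequality, applied to the event of winning, gives
\[
	\MI(v;Y,\Pi_t\mid V) \;\ge\; q\log\frac1{q_0}-\log2
	\;\ge\; \frac{k}{64}-\frac32\log2
	\;\ge\; \frac{m}{400} ~,
\]
where the last step uses $k\ge m/4$ and $m\ge1000$.
On the other hand,
\[
	\MI(v;Y,\Pi_t\mid V)=\MI(v;Y\mid V)+\beta_t\le h+\Phi_t ~.
\]
The theorem follows from \eqref{eq:growth} and $h\le s/2$.
\end{proof}

\subsection{Sections of Star Bodies} \label{sub:sections}

Lemma~\ref{lem:entropy} rests on the following inequality.
It is due to \citet{busemann} and \citet{grinberg}; for the version without convexity, see \citet{gardner}.
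Here $\omega_d$ is the volume of the unit ball of $\reals^d$.

\begin{theorem}[Busemann--Straus, Grinberg] \label{thm:bsg}
For $1\le k<m$ and every bounded Borel set $\Omega\subset\reals^m$,
\[
	\E_{U\sim\nu}\lr{\frac{\vol_k(\Omega\cap U)}{\omega_k}}^{m}
	\;\le\; \lr{\frac{\vol_m(\Omega)}{\omega_m}}^{k} .
\]
\end{theorem}

We pass from volumes to entropies by convex duality, as \citet{carlen} do for Brascamp--Lieb inequalities.
Recall the Donsker--Varadhan formula: for probability measures $Q$ and $P$ on a compact metric space,
\begin{align} \label{eq:dv}
	\KL(Q\,\|\,P)=\sup_f\set{\E_Qf-\log\E_Pe^f} ~,
\end{align}
where $f$ ranges over the continuous functions.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $f$ be a continuous function on the unit sphere, and consider the star body
\[
	\Omega=\set{ru ~:~ \norm{u}=1,\ 0\le r\le e^{f(u)/m}} .
\]
Define the continuous function $F(U)=\log\E_{\sigma_U}e^{kf/m}$.
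Integration in polar coordinates gives
\[
	\vol_m(\Omega)=\omega_m\,\E_\sigma e^f \qquad\text{and}\qquad \vol_k(\Omega\cap U)=\omega_k\,e^{F(U)} ~.
\]
So Theorem~\ref{thm:bsg} states that
\begin{align} \label{eq:functional}
	\log\E_\nu\,e^{mF} \;\le\; k\log\E_\sigma e^f ~.
\end{align}

For each $U$, apply \eqref{eq:dv} to the measures $Q_{v|U}$ and $\sigma_U$ with the function $kf/m$.
Multiplying by $m$ and averaging over $U\sim Q_U$, we get
\[
	k\,\E_{Q_v}f \;\le\; m\,\E_{Q_U}\KL(Q_{v|U}\,\|\,\sigma_U)+\E_{Q_U}[mF] ~.
\]
A second use of \eqref{eq:dv}, followed by \eqref{eq:functional}, bounds the last term:
\[
	\E_{Q_U}[mF] \;\le\; \KL(Q_U\,\|\,\nu)+\log\E_\nu\,e^{mF}
	\;\le\; \KL(Q_U\,\|\,\nu)+k\log\E_\sigma e^f ~.
\]
Therefore
\[
	k\lr{\E_{Q_v}f-\log\E_\sigma e^f} \;\le\; m\,\E_{Q_U}\KL(Q_{v|U}\,\|\,\sigma_U)+\KL(Q_U\,\|\,\nu) ~.
\]
By \eqref{eq:dv}, the supremum of the left-hand side over $f$ is $k\cdot\KL(Q_v\,\|\,\sigma)$.
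\end{proof}

\end{document}
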